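\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{\bf Isolated singularities of fully nonlinear Lane--Emden equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider nonnegative solutions of
\[
 -F(D^2u)=u^p\qquad\text{in }B_1\setminus\{0\}\subset\R^n,
\]
where $F$ is uniformly elliptic and positively homogeneous. No symmetry or growth assumption is made on $u$. Let $F$ be a Pucci operator with ellipticity ratio $\theta\le n/8$ and effective dimension $N$. For $\frac{N}{N-2}<p\le\frac{N+6\theta+2}{N+6\theta-2}$, we prove the Gidas--Spruck alternative: the singularity is removable, or $u$ is asymptotic to the explicit singular solution. In the same range, all positive solutions in $\R^n\setminus\{0\}$ are radial. Earlier classifications, due to Maia, Nornberg and Pacella, concern radial solutions. For an arbitrary operator with positive scaling exponent, in any dimension, we classify the singularities below, at and slightly above the Serrin exponent. In particular, the logarithmic asymptotics of Aviles extend to all such operators that are convex or concave.
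\end{abstract}

\section{Introduction}

This paper is about the behavior at the origin of nonnegative viscosity solutions of
\begin{equation}\label{eq:main}
 -F(D^2u)=u^p\qquad\text{in }B_1\setminus\{0\},
\end{equation}
where $B_1\subset\R^n$, $n\ge2$ and $p>1$. We assume that, for all symmetric matrices $A,B$ and all $t\ge0$,
\begin{equation}\label{eq:F}
 \M^-(A-B)\le F(A)-F(B)\le\M^+(A-B),\qquad F(tA)=tF(A).
\end{equation}
Here $0<\lambda\le\Lambda$, and the Pucci operators $\M^+(A)$ and $\M^-(A)$ are the maximum and the minimum of $a:A=\tr(aA)$ over $\lambda I\le a\le\Lambda I$. Condition \eqref{eq:F} describes the Isaacs operators of stochastic differential games. We write
\[
 \theta:=\frac\Lambda\lambda,\qquad \alpha:=\frac2{p-1}.
\]

For the Laplacian with $n\ge3$, the singularities of \eqref{eq:main} are well understood. Lions \cite{Lions} showed that a singular solution is asymptotic to a multiple of $|x|^{2-n}$ when $p<\frac n{n-2}$. Aviles \cite{Aviles} found a logarithmic correction with a universal constant at the Serrin exponent $p=\frac n{n-2}$. For $\frac n{n-2}<p<\frac{n+2}{n-2}$, Gidas and Spruck \cite{GS} proved that a singular solution is asymptotic to the explicit solution $c|x|^{-\alpha}$. Caffarelli, Gidas and Spruck \cite{CGS} treated the Sobolev exponent and proved the radial symmetry of singular solutions in $\R^n\setminus\{0\}$. See \cite{BVV} for larger exponents. Recent extensions concern equations with a drift \cite{XY}, the quasilinear Lane--Emden equation \cite{XY2,XY3} and $k$-Hessian equations \cite{MZ}. All these equations have a divergence structure.

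Much less is known under \eqref{eq:F}. The singularities of $F(D^2u)=0$ were classified by Labutin \cite{Labutin} and by Armstrong, Sirakov and Smart \cite{ASS}. By \cite{ASS}, the nonconstant solutions of $F(D^2u)=0$ in $\R^n\setminus\{0\}$ that are bounded below in $B_1$ and bounded above outside $B_1$ are exactly the functions $a\Phi+b$ with $a>0$, for one function $\Phi\in C^1(\R^n\setminus\{0\})$. We assume throughout that the scaling exponent of $F$ is positive. This means that
\[
 \Phi>0\text{ can be taken homogeneous of degree }-\gamma,\qquad\gamma=\gamma(F)>0 .
\]
For the Pucci operators $\Phi=|x|^{2-N}$, where the effective dimension $N$ is
\[
 N_+=1+\frac{n-1}\theta\quad\text{for }\M^+,\qquad N_-=1+(n-1)\theta\quad\text{for }\M^-.
\]
The Serrin exponent of $F$ is $p_s:=1+2/\gamma$. Extending a theorem of Cutr\`i and Leoni \cite{CL}, Armstrong and Sirakov \cite[Theorems 1.4 and 1.5]{AS} proved the following facts about $-F(D^2u)=u^p$.
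\begin{enumerate}
\item[(A)] If $1<p\le p_s$, there is no nontrivial nonnegative supersolution in any exterior domain.
\item[(B)] If $p>p_s$, there is a bounded positive solution in $\R^n$, or a positive solution in $\R^n\setminus\{0\}$ that is homogeneous of degree $-\alpha$.
\end{enumerate}
The \emph{radial} solutions for the Pucci operators were studied by Felmer and Quaas \cite{FQ}, and the radial singular solutions by Maia, Nornberg and Pacella \cite{MNP} and Demengel \cite{Demengel}. Moving planes apply to fully nonlinear equations \cite{DS}, but the Kelvin transform, which starts the procedure in \cite{CGS}, does not. To our knowledge, the classification of the singularities of \eqref{eq:main} without radial symmetry has remained open, even for the Pucci operators.

We first treat these operators. Let $\mu$ be the weight of the positive eigenvalues, so that $\mu=\Lambda$ for $\M^+$ and $\mu=\lambda$ for $\M^-$.

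\begin{theorem}\label{thm:pucci}
Let $F=\M^+$ or $F=\M^-$, let $n\ge8\theta$, and suppose that
\begin{equation}\label{eq:range}
 \frac N{N-2}<p\le\frac{N+6\theta+2}{N+6\theta-2}.
\end{equation}
\begin{enumerate}
\item[(1)] Every positive solution of $-F(D^2u)=u^p$ in $\R^n\setminus\{0\}$ is radially symmetric about the origin.
\item[(2)] A nonnegative solution of \eqref{eq:main} either extends to a $C^2$ solution in $B_1$, or satisfies
\[
 \lim_{x\to0}|x|^\alpha u(x)=\big[\mu\alpha(N-2-\alpha)\big]^{\frac1{p-1}}.
\]
\end{enumerate}
\end{theorem}

Statement (2) is false at $p=\frac{N+2}{N-2}$, where there are radial solutions with $|x|^\alpha u$ nonconstant and periodic in $\log|x|$ (see \cite{FQ,MNP}). The exponents between $\frac N{N-2}$ and this value correspond to $\frac{N-2}2<\alpha<N-2$, while \eqref{eq:range} reads
\begin{equation}\label{eq:alpha}
 \frac{N-2}2+3\theta\le\alpha<N-2 .
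\end{equation}
The part left out has length $3\theta$ in every dimension. So the range \eqref{eq:range} is asymptotically sharp as $n\to\infty$ with $\theta$ fixed. We do not settle the remaining exponents. When $n<8\theta$ or \eqref{eq:range} is empty, we obtain only what Theorems \ref{thm:general} and \ref{thm:serrin} give.

The proof of symmetry uses neither reflections nor integral identities. We view the radial and angular parts of $|x|\nabla\log u$ as a map into the plane. A Bernstein computation shows that its image cannot touch from inside any member of a certain family of confocal ellipses. These ellipses shrink to a segment, on which the angular part vanishes.

The next two theorems hold in every dimension, and $F$ need not be smooth, convex or rotationally invariant.

\begin{theorem}\label{thm:general}
There is $\varepsilon=\varepsilon(F)>0$ with the following property. Let $1<p\le p_s+\varepsilon$ and $p\ne p_s$. A nonnegative solution $u$ of \eqref{eq:main} either extends continuously to $B_1$, or behaves as follows as $x\to0$.
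\begin{enumerate}
\item[(1)] If $p<p_s$, then $u/\Phi$ has a finite positive limit.
\item[(2)] If $p>p_s$, then $u/U\to1$, where $U$ is the unique positive solution in $\R^n\setminus\{0\}$ that is homogeneous of degree $-\alpha$.
\end{enumerate}
Unbounded solutions exist in both cases.
\end{theorem}

\begin{theorem}\label{thm:serrin}
Let $p=p_s$. A nonnegative solution $u$ of \eqref{eq:main} either extends continuously to $B_1$, or satisfies
\begin{equation}\label{eq:log}
 C^{-1}\le\Big(\log\frac1{|x|}\Big)^{\gamma/2}\frac{u(x)}{\Phi(x)}\le C
\end{equation}
near the origin, with $C=C(F)$. Solutions of the second kind exist, and the quotient of any two of them tends to $1$ at the origin. If $F$ is convex or concave, the middle term of \eqref{eq:log} converges to a constant depending only on $F$. For the Pucci operators this constant is $\big(\frac\mu2(N-2)^2\big)^{\frac{N-2}2}$.
\end{theorem}

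In both theorems, the continuous extension is a solution in $B_1$ if $F$ is convex or $\theta<n-1$. Without some such condition, bounded singularities may be nonremovable even for $F(D^2u)=0$; see \cite{ASS}.

A general $F$ has no energy and cannot be linearized. We therefore compare two solutions directly, using one of them as the radial variable. The extreme values of their quotient on its level sets obey a monotonicity formula, which is the main tool for Theorems \ref{thm:general} and \ref{thm:serrin}.

\begin{remark}\normalfont
The number $\varepsilon$ has to depend on $F$, even among rotationally invariant operators with $\Phi=|x|^{2-n}$. Let $n\ge3$ and $\frac n{n-2}<p<\frac{n+2}{n-2}$. Let $\lambda_1(A)$ be the least eigenvalue of $A$, fix $0<\delta<\frac{n-2-\alpha}{\alpha+1}$, and put
\[
 F_0(A)=\tr A+(2\alpha+3-n)\lambda_1(A),\qquad F(A)=\max\{\tr A,\delta F_0(A)\}.
\]
Since $F$ vanishes on traceless matrices, $\Phi=|x|^{2-n}$. For $g=|x|-tx_n$ with $|t|<1$, we have $D^2g^{-\alpha}=\alpha g^{-\alpha-2}A$, where $A=(\alpha+1)\nabla g\otimes\nabla g-gD^2g$. Here $\lambda_1(A)=-g/|x|$ and $|\nabla g|^2=2g/|x|-1+t^2$. Hence $F_0(A)=-(\alpha+1)(1-t^2)$. For small $|t|$ we also have $\tr A<\delta F_0(A)$. Thus, for every small $t$, a multiple of $(|x|-tx_n)^{-\alpha}$ solves \eqref{eq:main}.
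\end{remark}

Section \ref{sec:tools} contains the upper bound, the removability results and the monotonicity formula. Theorems \ref{thm:pucci}, \ref{thm:general} and \ref{thm:serrin} are proved in Sections \ref{sec:pucci}, \ref{sec:general} and \ref{sec:serrin}. By the strong maximum principle, it suffices to consider positive solutions. We call a solution \emph{singular} if it is unbounded near the origin.

\section{Upper bounds, removability and a monotonicity formula}\label{sec:tools}

We use the basic theory in \cite{CC}: comparison, stability, the Harnack inequality, interior $C^{1,\delta}$ estimates, H\"older estimates up to the boundary, and interior $C^{2,\delta}$ estimates for convex or concave operators.

Two further facts will be needed. First, if $F(D^2u)\le f$ and $F(D^2v)\ge g$ with $f,g$ continuous, then $\M^-(D^2(u-v))\le f-g$ (see \cite[Section 2]{AS}). In particular,
\begin{equation}\label{eq:touch}
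 f\ge g\quad\text{at every local minimum of }u-v .
\end{equation}
Second, let $v\in C^1$ solve $F(D^2v)=g$, and let $h\in C^2$ with $h'>0$. Composing test functions with $h^{-1}$ gives
\begin{equation}\label{eq:chain}
 \M^-\big(h''(v)\nabla v\otimes\nabla v\big)\le F(D^2h(v))-h'(v)g\le\M^+\big(h''(v)\nabla v\otimes\nabla v\big).
\end{equation}

We normalize $\max_{\partial B_1}\Phi=1$ and set
\[
 \varrho:=\Phi^{-1/\gamma},\qquad V:=\varrho^2u^{p-1},\qquad M(r):=\max_{\{\varrho=r\}}u .
\]
Then $|x|\le\varrho\le C|x|$, and \eqref{eq:main} becomes $F(D^2u)+V\varrho^{-2}u=0$.

\begin{lemma}\label{lem:upper}
Let $p_j\to p>1$, and suppose that $-F(D^2u)=u^p$ has no bounded positive solution in $\R^n$. Then there is a constant $C$ such that, for all large $j$, every positive solution of \eqref{eq:main} with exponent $p_j$ satisfies $|x|^2u^{p_j-1}\le C$ in $B_{1/2}\setminus\{0\}$.
\end{lemma}

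\begin{proof}
Otherwise, along a subsequence, there are solutions $u_j$ such that $m_j:=u_j^{(p_j-1)/2}$ satisfies $\sup_{B_{1/2}\setminus\{0\}}|x|m_j\to\infty$. The doubling lemma \cite[Lemma 5.1]{PQS} gives points $y_j$ and numbers $k_j\to\infty$ such that the ball of radius $k_j/m_j(y_j)$ about $y_j$ lies in $B_1\setminus\{0\}$, and $m_j\le2m_j(y_j)$ in this ball. A subsequence of $u_j(y_j+x/m_j(y_j))/u_j(y_j)$ then converges to a bounded positive solution in $\R^n$, which is a contradiction.
\end{proof}

We shall also apply this lemma to constant sequences $p_j$. When $V$ is bounded, the Harnack inequality holds on annuli of fixed ratio with a uniform constant, and $|x||\nabla u|\le Cu$.

The next proof adapts the two-step barrier argument of \cite[Lemma 2.2]{XY}. Sums of supersolutions of $F$ need not be supersolutions, so we take all barriers to be concave functions of $\Phi$. Powers of $\Phi$ were used in this way in \cite{AS,ASS}.

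\begin{lemma}\label{lem:barrier}
Let $0<\beta<\min\{\alpha,\gamma/2\}$, and let $u$ be a singular solution of \eqref{eq:main} with $\limsup_{x\to0}V<\lambda\beta(\gamma-\beta)$. Then, for some $r_0>0$,
\begin{equation}\label{eq:growth}
 M(r)\le2(r_1/r)^{\gamma-\beta}M(r_1)\qquad\text{whenever }0<r_1<r<r_0 .
\end{equation}
\end{lemma}

\begin{proof}
Since $x\cdot\nabla\Phi=-\gamma\Phi$, we have $|\nabla\Phi|\ge\gamma\Phi/\varrho$. For increasing concave $h$, \eqref{eq:chain} therefore gives
\begin{equation}\label{eq:concave}
 F(D^2h(\Phi))\le\lambda\gamma^2\varrho^{-2}\Phi^2h''(\Phi).
\end{equation}
Note that $\gamma^2\Phi^2h''(\Phi)=-b(\gamma-b)\varrho^{-b}$ when $h(\Phi)=\varrho^{-b}$. Call $\Psi=h(\Phi)>0$ a \emph{barrier} if $h$ is increasing and concave and the right side of \eqref{eq:concave} is less than $-V\varrho^{-2}\Psi$. By \eqref{eq:touch}, $u/\Psi$ then has no interior local maximum.

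Choose $r_0$ so that $V<\lambda\beta(\gamma-\beta)$ in $\{\varrho\le r_0\}$. In this set $A\varrho^{-\beta}+B\varrho^{\beta-\gamma}$ is a barrier for all $A,B>0$. Hence
\begin{equation}\label{eq:three}
 M(r)\le(r_0/r)^\beta M(r_0)+(r_1/r)^{\gamma-\beta}M(r_1),\qquad r_1<r<r_0 .
\end{equation}

Suppose that $\liminf_{r\to0}r^{\gamma-\beta}M(r)=0$. Then \eqref{eq:three} gives $u\le C\varrho^{-\beta}$, so $V\le C\varrho^\delta$ with $\delta=2-\beta(p-1)>0$. Choose $r_2<r_0$ with $2Cr_2^\delta<\lambda\delta(\gamma+\delta)$. For all $A,B>0$, the function
\[
 \Psi=A(2r_2^\delta-\varrho^\delta)+B\varrho^{\beta-\gamma}
\]
is a barrier in $\{\varrho\le r_2\}$, and $u/\Psi\to0$ at the origin. Taking $A=r_2^{-\delta}M(r_2)$ and letting $B\to0$, we find that $u$ is bounded near the origin. This is a contradiction.

Thus $M(r)\ge cr^{\beta-\gamma}$ for small $r$. The first term on the right of \eqref{eq:three} is then at most $M(r)/2$ for small $r$, and \eqref{eq:growth} follows with a smaller $r_0$.
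\end{proof}

For bounded singularities we use a tilting argument of the kind found in \cite{CLN}.

\begin{lemma}\label{lem:bounded}
A solution of \eqref{eq:main} that is bounded near the origin extends continuously to $B_1$. If $F$ is convex or $\theta<n-1$, the extension solves the equation in $B_1$.
\end{lemma}

\begin{proof}
For large $C$, the function $z=u+C|x|^2$ satisfies $F(D^2z)\ge0$ in $B_{1/2}\setminus\{0\}$. Let $l$ be a linear function and $r<1/2$. Comparing $z-l$ with $\max_{\partial B_r}(z-l)+t\Phi$ and letting $t\downarrow0$, we get
\begin{equation}\label{eq:max}
 z-l\le\max_{\partial B_r}(z-l)\qquad\text{in }B_r\setminus\{0\}.
\end{equation}
Let $S(r)=\sup_{B_r\setminus\{0\}}u$. By \eqref{eq:max}, the minimum of $S(2r)-u$ on $\partial B_r$ tends to $0$ with $r$. By the Harnack inequality, so does the maximum. Hence $u$ has a limit at the origin.

Let $\varphi\in C^2$ touch $u$ strictly from above at the origin. For a small vector $e$, let $x_e$ be a maximum point of $u-\varphi-e\cdot x$ in a fixed small ball. Then $x_e\to0$ as $e\to0$. If $x_e=0$ for all small $e$, then $u\le\varphi-c|x|$ near the origin. This contradicts \eqref{eq:max} with $l=\nabla\varphi(0)\cdot x$. So $x_e\ne0$ along a sequence $e\to0$, and the equation at these points gives $F(D^2\varphi(0))\ge-u(0)^p$.

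The supersolution property follows in the same way from the minimum principle for $u-l$. This principle holds as soon as $F(D^2\tilde\Phi)\ge0$ for some $\tilde\Phi$ tending to $-\infty$ at the origin. If $\theta<n-1$, take $\tilde\Phi=-|x|^{2-N_+}$. If $F$ is convex, it dominates a linear elliptic operator, and we take the negative of the fundamental solution of that operator.
\end{proof}

We come to the monotonicity formula. Let $u,v$ be positive $C^1$ solutions of
\[
 F(D^2u)+V\varrho^{-2}u=0,\qquad F(D^2v)+W\varrho^{-2}v=0
\]
in a punctured neighborhood of the origin, with $V,W$ continuous. Assume that, for a small $\eta>0$,
\begin{equation}\label{eq:close}
 0\le V,W\le\eta,\qquad|x||\nabla\log(u/\Phi)|\le\eta,\qquad|x||\nabla\log(v/\Phi)|\le\eta .
\end{equation}
Then $|x\cdot\nabla\log v+\gamma|\le\eta$. For large $s$, the level set $\Sigma_s:=\{v=e^s\}$ meets each ray exactly once. It lies in an annulus whose radii have ratio at most $C(F)$. Put
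\[
 z:=\log\frac uv,\qquad z_-(s):=\min_{\Sigma_s}z,\qquad z_+(s):=\max_{\Sigma_s}z .
\]
Differentiation along rays shows that $z_\pm$ are Lipschitz, with
\begin{equation}\label{eq:lip}
 |z_\pm'|\le\frac{2\eta}{\gamma-\eta}\le\frac14 .
\end{equation}

\begin{lemma}\label{lem:mono}
There are $\eta_0>0$ and $C_0\ge1$, depending only on $F$, such that the following holds for $\eta\le\eta_0$. Let $g\ge0$ be locally Lipschitz on an interval $I$, with $|g'|\le g/4$. Assume one of the following:
\begin{enumerate}
\item[(a)] $W-V\le g(s)$ on $\Sigma_s$ for all $s\in I$, and $Y:=C_0g$;
\item[(b)] $W-V\le-g(s)$ on $\Sigma_s$ for all $s\in I$, and $Y:=-g/C_0$.
\end{enumerate}
Then, outside a null set, the function
\[
 s\longmapsto e^{s/2}\big(z_-'(s)-Y(s)\big)^+
\]
is nonincreasing on $I$. The same is true with $-z_+$ in place of $z_-$ and $V-W$ in place of $W-V$.
\end{lemma}

\begin{proof}
Let $\varphi\in C^2$ touch $z_-$ from below at $s$. Then $|\varphi'(s)|\le1/4$. Put $h(t)=te^{\varphi(\log t)}$, so that
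\[
 h'(t)=e^\varphi(1+\varphi'),\qquad th''(t)=e^\varphi\big(\varphi''+\varphi'+\varphi'^2\big).
\]
The function $u-h(v)$ has a local minimum, equal to zero, at some $x_0\in\Sigma_s$. By \eqref{eq:touch} and \eqref{eq:chain}, there is $\lambda'\in\{\lambda,\Lambda\}$ such that
\[
 -V\varrho^{-2}u\ge-h'(v)W\varrho^{-2}v+\lambda'h''(v)|\nabla v|^2\qquad\text{at }x_0 .
\]
Dividing by $u(x_0)=v(x_0)e^{\varphi(s)}$, we obtain
\begin{equation}\label{eq:ode}
 \varphi''+\beta\varphi'\le b\,(W-V)(x_0),\qquad b:=\frac{v^2}{\lambda'\varrho^2|\nabla v|^2},\quad\beta:=1+\varphi'-bW .
\end{equation}
By \eqref{eq:close}, $C_1^{-1}\le b\le C_1$ with $C_1=C_1(F)\ge1$, and $\frac12\le\beta\le2$ if $\eta_0$ is small.

In particular $z_-''\le C$ in the viscosity sense, so $z_-$ is semiconcave. Thus the singular part of the measure $z_-''$ is nonpositive. Moreover, $z_-$ satisfies an inequality of the form \eqref{eq:ode} almost everywhere, with $b$ and $\beta$ in the same ranges.

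Take $C_0=4C_1$. In case (a) we have $Y'+\beta Y\ge Y/4=C_1g$. In case (b) we have $Y'+\beta Y\ge\frac94Y\ge-g/C_1$. In both cases $y:=z_-'-Y$ satisfies $y'\le-\beta y$ almost everywhere, and the singular part of $y'$ is nonpositive. Hence $(y^+)'\le-\frac12y^+$ in the sense of distributions, which is the assertion.

If $\varphi$ touches $z_+$ from above, the same computation gives \eqref{eq:ode} with the inequality reversed. This proves the last statement.
\end{proof}

\section{Proof of Theorem \ref{thm:pucci}}\label{sec:pucci}

In this section the hypotheses of Theorem \ref{thm:pucci} are in force. Thus $\gamma=N-2$, $\varrho=|x|$, and solutions are of class $C^2$. Let $\mu'$ be the weight of the negative eigenvalues, so that $N-1=(n-1)\mu'/\mu$. We write $a(y,y')=ay\cdot y'$.

We say that $a$ is \emph{optimal} for $B$ if $\lambda I\le a\le\Lambda I$ and $a:B=F(B)$. Such a matrix acts as $\mu$ on the positive eigenspaces of $B$ and as $\mu'$ on the negative ones. In particular, it commutes with $B$.

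The first lemma justifies Bernstein's method although $F$ is not differentiable.

\begin{lemma}\label{lem:bernstein}
Let $u>0$ solve $F(D^2u)+\kappa u^p=0$ near $x_0$, with a constant $\kappa\ge0$. Let each of $J_1,\dots,J_m$ be a constant multiple of one of the functions
\[
 \partial_iu,\qquad x_i\partial_ju-x_j\partial_iu,\qquad\alpha u+x\cdot\nabla u .
\]
If $P=\sum_l(J_l/u)^2$ has a local maximum at $x_0$, then there is an optimal matrix $a$ for $B:=D^2u(x_0)/u(x_0)$ such that
\begin{equation}\label{eq:bernstein}
 \frac2\alpha F(B)\,P+\sum_la\Big(\nabla\frac{J_l}u,\nabla\frac{J_l}u\Big)\le0\qquad\text{at }x_0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $F_k\to F$ be mollifications of $F$. They are convex or concave, with the same ellipticity constants. In a small ball about $x_0$, solve $F_k(D^2u_k)=-\kappa u^p$ with boundary values $u$. Then $u_k\in C^3$ by Schauder theory, and $u_k\to u$ in $C^2_{\rm loc}$ by the uniform $C^{2,\delta}$ estimates.

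Define $J_{l,k}$ and $P_k$ from $u_k$. The function $P_k-|x-x_0|^4$ has a local maximum at a point $x_k\to x_0$. Along a subsequence, $a_k:=DF_k(D^2u_k(x_k))$ converges to a subgradient or supergradient $a$ of $F$ at $D^2u(x_0)$. Since $F$ is homogeneous, $a$ is optimal for $B$.

At $x_k$ we have $a_k:D^2\partial_iu_k=-\kappa pu^{p-1}\partial_iu$. Also, $a$ commutes with $D^2u(x_0)$, $a:D^2u(x_0)=-\kappa u(x_0)^p$, and $\alpha+2=\alpha p$. These facts give
\[
 a_k:D^2J_{l,k}(x_k)\longrightarrow-\kappa pu^{p-1}J_l(x_0).
\]
As $F(B)=-\kappa u(x_0)^{p-1}$, it follows that
\[
 \tfrac12a_k:D^2P_k(x_k)\longrightarrow(p-1)F(B)P-a(\nabla\log u,\nabla P)+\sum_la\Big(\nabla\frac{J_l}u,\nabla\frac{J_l}u\Big),
\]
evaluated at $x_0$. This limit is nonpositive, and $\nabla P(x_0)=0$.
\end{proof}

To apply Lemma \ref{lem:upper} we need a Liouville theorem. It follows from a gradient estimate of Cheng--Yau type \cite{CY}; compare \cite{WW} for the Laplacian.

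\begin{lemma}\label{lem:liouville}
The equation $-F(D^2u)=u^p$ has no bounded positive solution in $\R^n$.
\end{lemma}

\begin{proof}
For such a solution, $\sup|\nabla\log u|$ is positive and finite. Take a maximizing sequence $x_j$ and a limit of $u(x_j+\cdot)/u(x_j)$. We obtain a positive solution of $F(D^2u)+\kappa u^p=0$, with $\kappa\ge0$, for which $|\nabla\log u|$ has a positive maximum at $0$.

At this point put $\xi=\nabla\log u$, $H=D^2\log u$ and $Y=-F(B)\ge0$. Then $B=H+\xi\otimes\xi$ and $H\xi=0$. So $|\xi|^2$ is an eigenvalue of $B$. The negative eigenvalues $-h_i$ of $B$, of which there are at most $n-1$, are eigenvalues of $H$ with the same eigenvectors. They satisfy $\mu'\sum h_i\ge Y+\mu|\xi|^2$. Lemma \ref{lem:bernstein} gives
\[
 \frac2\alpha Y|\xi|^2\ge\tr(HaH)\ge\mu'\sum h_i^2\ge\frac{(Y+\mu|\xi|^2)^2}{\mu(N-1)} .
\]
The right side is positive and at least $4Y|\xi|^2/(N-1)$. This is impossible, because $2\alpha>N-1$ by \eqref{eq:alpha}.
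\end{proof}

The following lemma is the main step.

\begin{lemma}\label{lem:symmetry}
Every positive solution of $-F(D^2u)=u^p$ in $\R^n\setminus\{0\}$ is radial.
\end{lemma}

\begin{proof}
By Lemmas \ref{lem:upper} and \ref{lem:liouville} and scaling, $|x|^2u^{p-1}$ and $|x||\nabla\log u|$ are bounded. Put
\[
 \xi=\nabla\log u,\qquad T=\alpha+x\cdot\xi,\qquad\Omega_{ij}=x_i\xi_j-x_j\xi_i,\qquad\Theta=\Big(\sum_{i<j}\Omega_{ij}^2\Big)^{1/2}.
\]
We must show that $\Theta\equiv0$. Suppose not.

\medskip\noindent\emph{Step 1: a touching ellipse.} For $R>\sqrt2\,\alpha$ let $d=(R^2-2\alpha^2)^{1/2}$, and consider the sets
\[
 \big\{(T,\Theta):\ T^2/R^2+\Theta^2/d^2\le1\big\}.
\]
They increase strictly with $R$ and exhaust the plane. Their intersection lies in $\{\Theta=0\}$. Hence there is $R>\sqrt2\,\alpha$ such that
\[
 P:=T^2+\frac{R^2}{d^2}\Theta^2\qquad\text{satisfies}\qquad\sup P=R^2 .
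\]
Take a maximizing sequence $x_j$, pass to a limit of $u(|x_j|\,\cdot)/u(x_j)$, and rotate. We may then assume that $F(D^2u)+\kappa u^p=0$ with $\kappa\ge0$, that $P$ attains its maximum $R^2$ at $e_1$, and that at this point
\[
 \xi=(T-\alpha,\Theta,0,\dots,0),\qquad T=R\cos\phi,\qquad\Theta=d\sin\phi .
\]

\medskip\noindent\emph{Step 2: the inequality at the maximum.} All quantities are now evaluated at $e_1$. Define
\[
 S=D^2\log u+e_1\otimes\xi+\xi\otimes e_1-\xi_1I .
\]
Direct differentiation gives
\[
 \nabla T=Se_1,\qquad\nabla\Omega_{1j}=Se_j\quad(j\ge2),\qquad\nabla\Omega_{2j}=-\Theta e_j\quad(j\ge3).
\]
The condition $\nabla P=0$ reads $d\cos\phi\,Se_1+R\sin\phi\,Se_2=0$. So there is a vector $y$ with $Se_1=-R\sin\phi\,y$ and $Se_2=d\cos\phi\,y$. With $y_j=Se_j$ and $\tau=(-R\sin\phi,d\cos\phi,0,\dots,0)$, we have
\begin{equation}\label{eq:S}
 S=\tau\otimes y+\sum_{j\ge3}e_j\otimes y_j .
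\end{equation}
Multiplying \eqref{eq:bernstein} by $\alpha^2/R^2$, we obtain
\begin{equation}\label{eq:key}
 0\ge2\alpha F(B)+\alpha^2a(y,y)+\sum_{j\ge3}\Big(\frac{\alpha^2}{d^2}a(y_j,y_j)+\alpha^2\sin^2\phi\;a_{jj}\Big).
\end{equation}
Since $B=D^2\log u+\xi\otimes\xi$, we also have
\begin{equation}\label{eq:B}
 B=S+\xi\otimes\xi+G+\xi_1\sum_{j\ge3}e_j\otimes e_j,\qquad
 G=\begin{pmatrix}-\xi_1&-\xi_2\\-\xi_2&\xi_1\end{pmatrix}\oplus0 .
\end{equation}
The $2\times2$ block of $G$ has eigenvalues $\pm|\xi|$.

\medskip\noindent\emph{Step 3: the geometry of the ellipse.} Put $q=\alpha\cos\phi$. From $d^2=R^2-2\alpha^2$ we get
\[
 |\xi|^2=R^2-2Rq+2q^2-\alpha^2=\tfrac12(R-2q)^2+\tfrac12d^2>0
\]
and
\begin{equation}\label{eq:identity}
 2\alpha\xi_1-d^2+\alpha^2\sin^2\phi=q^2-|\xi|^2 .
\end{equation}
It follows that $R^2\le2(R-2q)^2+8q^2\le4|\xi|^2+8q^2$. Since $|\tau|^2=R^2-2q^2$ and $\alpha^2\le R^2/2$, this yields
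\begin{equation}\label{eq:tau}
 |\tau|^2\le4|\xi|^2+6q^2,\qquad2\alpha|\xi|\le\tfrac12\alpha^2+2|\xi|^2\le3|\xi|^2+2q^2 .
\end{equation}

\medskip\noindent\emph{Step 4: the operator $\M^-$.} Insert $F(B)=a:B$, \eqref{eq:S} and \eqref{eq:B} in \eqref{eq:key}. Completing squares gives
\[
 2\alpha a(\tau,y)+\alpha^2a(y,y)\ge-a(\tau,\tau),\qquad
 2\alpha a(e_j,y_j)+\frac{\alpha^2}{d^2}a(y_j,y_j)\ge-d^2a_{jj}.
\]
Together with \eqref{eq:identity}, this shows that
\[
 0\ge2\alpha a(\xi,\xi)+2\alpha\,a:G-a(\tau,\tau)+(q^2-|\xi|^2)\sum_{j\ge3}a_{jj}.
\]
Divide by $\lambda$, and use $a:G\ge-(\Lambda-\lambda)|\xi|$ and \eqref{eq:tau}. We get
\begin{align*}
 0&\ge2\alpha|\xi|^2-2\alpha(\theta-1)|\xi|-\theta|\tau|^2+(n-2)(q^2-\theta|\xi|^2)\\
 &\ge\big(2\alpha+3-(n+5)\theta\big)|\xi|^2+(n-8\theta)q^2 .
\end{align*}
By \eqref{eq:alpha}, $2\alpha\ge(n+5)\theta-1$. Since $n\ge8\theta$ and $\xi\ne0$, the last line is positive. This is a contradiction.

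\medskip\noindent\emph{Step 5: the operator $\M^+$.} Here $F(B)\ge\operatorname{diag}(\Lambda,\Lambda,\lambda,\dots,\lambda):B$, that is,
\[
 F(B)\ge\Lambda\big(\tau\cdot y+|\xi|^2\big)+\lambda\sum_{j\ge3}(e_j\cdot y_j+\xi_1).
\]
Insert this in \eqref{eq:key}, use $a\ge\lambda I$ in the other terms, and divide by $\lambda$. Completing squares and using \eqref{eq:identity} and \eqref{eq:tau}, we get
\begin{align*}
 0&\ge2\alpha\theta|\xi|^2-\theta^2|\tau|^2+(n-2)(q^2-|\xi|^2)\\
 &\ge\big(2\alpha\theta-n+2-4\theta^2\big)|\xi|^2+(n-2-6\theta^2)q^2 .
\end{align*}
By \eqref{eq:alpha}, the first coefficient is at least $2\theta^2-\theta+1>0$. Also, \eqref{eq:alpha} forces $N-2>6\theta$, that is, $n-1>6\theta^2+\theta$. So the second coefficient is positive too, and we again have a contradiction.
\end{proof}

The radial equation changes its form where $u''$ changes sign. We now show that this does not happen. Put $t=\log r$, $w=r^\alpha u$, and
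\[
 k_0=\alpha(\gamma-\alpha)>0,\qquad k_1=2\alpha-\gamma .
\]
By \eqref{eq:alpha}, $6\le k_1<\alpha$. After multiplying $u$ and $F$ by constants, we may assume in the rest of this section that $\mu=1$. The energy
\[
 E=\tfrac12\dot w^2-\tfrac12k_0w^2+\tfrac1{p+1}w^{p+1}
\]
attains its minimum $E_*<0$ over $w\ge0$ only at $(w,\dot w)=(L,0)$, where $L=k_0^{1/(p-1)}$.

\begin{lemma}\label{lem:radial}
If $u$ is a positive solution in $\R^n\setminus\{0\}$, then
\begin{equation}\label{eq:fowler}
 \ddot w-k_1\dot w-k_0w+w^p=0\qquad\text{in }\R,
\end{equation}
and $E\to E_*$ as $t\to-\infty$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:symmetry}, $u=u(r)$. The equation gives $u''<0$ wherever $u'\ge0$. So if $u'(r_0)\ge0$, then $u'>0$ on $(0,r_0)$, and $u$ is bounded. This contradicts Lemmas \ref{lem:bounded} and \ref{lem:liouville}. Hence $u'<0$.

As in \cite{MNP}, we use the positive variables $X=-ru'/u$ and $Z=-ru^p/u'$. The functions $X$, $w$ and $\dot w$ are bounded. With $Q=-ru''/u'$,
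\[
 \dot X=X(1+X-Q),\qquad\dot Z=Z(1-pX+Q).
\]
Where $Z>N-1$ we have $Q<0$. Where $Z\le N-1$ we have $Q=N-1-Z$, equation \eqref{eq:fowler} holds, and $\dot E=k_1\dot w^2$. Moreover,
\[
 E=\tfrac12w^2e(X,Z),\qquad e(X,Z)=X^2-2\alpha X+\alpha k_1+\frac\alpha{\alpha+1}XZ .
\]
Since $1\le k_1<\alpha$,
\begin{equation}\label{eq:e1}
 e(X,N-1)=X^2-\frac{\alpha(k_1+1)}{\alpha+1}X+\alpha k_1>(X-k_1)^2\ge0 .
\end{equation}
The function $e(X,\gamma-X)$ is convex. It equals $-k_0/(\alpha+1)$ at $X=\alpha$ and $-(\gamma-\alpha)k_1$ at $X=\gamma$. Hence
\begin{equation}\label{eq:e2}
 e(X,\gamma-X)<0\qquad\text{for }\alpha\le X\le\gamma .
\end{equation}

Suppose that $Z>N-1$ at some time. As long as this persists, $\dot X\ge X$. So there is a first later time $t_1$ with $Z(t_1)=N-1$. There $\dot X>0$ and $\dot Z\le0$, so $pX(t_1)\ge1$. Let $t_2\in(t_1,\infty]$ be the first zero of $\dot X$ after $t_1$. On $(t_1,t_2)$ we have $pX>1$, so $\dot Z<0$ whenever $Z\ge N-1$. Thus $Z\le N-1$ on this interval, and $E\ge E(t_1)>0$ there by \eqref{eq:e1}.

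If $t_2=\infty$, then $\int_{t_1}^\infty\dot w^2<\infty$, and $w$ tends to one of the equilibria $0$ and $L$. This is impossible, because their energies are not positive. If $t_2<\infty$, then $X+Z-\gamma$ is positive on $(t_1,t_2)$ and vanishes at $t_2$. Hence $0\ge\dot Z=Z(2-(p-1)X)$ at $t_2$, that is, $X(t_2)\ge\alpha$. By \eqref{eq:e2}, $E(t_2)<0$, which is also impossible.

So \eqref{eq:fowler} holds on $\R$. The energy is nondecreasing, and its limits at $\pm\infty$ belong to $\{E_*,0\}$. If the limit at $-\infty$ were $0$, then $E\equiv0$ and $w\equiv0$. Therefore this limit is $E_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pucci}]
Part (1) is Lemma \ref{lem:symmetry}. Let $u>0$ solve \eqref{eq:main}. By Lemmas \ref{lem:upper} and \ref{lem:liouville}, $u\le C|x|^{-\alpha}$ near the origin. So the functions $r^\alpha u(r\,\cdot)$ are precompact in $C^2_{\rm loc}(\R^n\setminus\{0\})$ as $r\to0$. Each limit is zero or is a radial solution as in Lemma \ref{lem:radial}. Put $w(t)=e^{\alpha t}u(e^te_1)$, and let $E(t)$ be its energy.

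Suppose first that $w\to0$ as $t\to-\infty$. Then $V\to0$ by the Harnack inequality. If $u$ were singular, Lemma \ref{lem:barrier} with $\beta<\gamma-\alpha$ would give $M(r)\ge cr^{\beta-\gamma}$, contrary to the upper bound. So the singularity is removable by Lemma \ref{lem:bounded}, and $u\in C^2(B_1)$.

Otherwise some limit is nonzero, and Lemma \ref{lem:radial} gives $\liminf_{t\to-\infty}E=E_*$. Suppose that $\limsup_{t\to-\infty}E>e_0$ for some $e_0\in(E_*,0)$. Then there are $s_j<t_j\to-\infty$ with
\[
 E(s_j)=e_0,\qquad E\le e_0\text{ on }[s_j,t_j],\qquad E(t_j)\to E_* .
\]
Since $\dot E$ is bounded, $t_j-s_j\ge c>0$. A limit of $w(s_j+\cdot)$ solves \eqref{eq:fowler}, has energy $e_0$ at $0$, and has energy at most $e_0$ on $[0,c]$. It is therefore an equilibrium, which is impossible because $e_0\notin\{E_*,0\}$.

Hence $E\to E_*$ and $w\to L$. Since all limits of $r^\alpha u(r\,\cdot)$ are radial, they all equal $L|x|^{-\alpha}$. Undoing the normalization $\mu=1$ gives (2).
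\end{proof}

\section{Proof of Theorem \ref{thm:general}}\label{sec:general}

We return to a general operator $F$. The lemmas of this section include the case $p=p_s$, which is needed in Section \ref{sec:serrin}. We write $f\asymp g$ if $C^{-1}g\le f\le Cg$ with $C=C(F)$. The number $\varepsilon\le1$ will be decreased finitely many times.

We begin by checking that the monotonicity formula applies to singular solutions.

\begin{lemma}\label{lem:close}
For every $\eta>0$ there is $\varepsilon>0$ such that, if $1<p\le p_s+\varepsilon$ and $u$ is a singular solution of \eqref{eq:main}, then
\[
 V\le\eta\quad\text{and}\quad|x||\nabla\log(u/\Phi)|\le\eta\qquad\text{near the origin}.
\]
In particular, both quantities tend to zero at the origin when $p\le p_s$.
\end{lemma}

\begin{proof}
Otherwise the conclusion fails for singular solutions $u_j$ with exponents $p_j$, where either $p_j\equiv p\le p_s$ or $p_j\downarrow p=p_s$. By (A) and Lemma \ref{lem:upper}, the functions $V_j$ are uniformly bounded in $B_{1/2}\setminus\{0\}$.

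We claim that $\delta_j:=\limsup_{x\to0}V_j$ tends to $0$. If not, suitable rescalings $r_j^{2/(p_j-1)}u_j(r_j\,\cdot)$ with $r_j\to0$ converge along a subsequence to a nontrivial solution in $\R^n\setminus\{0\}$. This contradicts (A).

So Lemma \ref{lem:barrier} applies to $u_j$ with $\beta=\gamma/4$ for large $j$. Choose a point $x_j$ where the conclusion fails, with $r_j:=\varrho(x_j)$ so small that $V_j\le\delta_j+1/j$ and \eqref{eq:growth} hold up to the radius $jr_j$. By the Harnack inequality and the $C^{1,\delta}$ estimates, a subsequence of $u_j(r_j\,\cdot)/M_j(r_j)$ converges in $C^1_{\rm loc}(\R^n\setminus\{0\})$ to a positive solution of $F(D^2v)=0$. It satisfies $\max_{\{\varrho=1\}}v=1$, and $v\le2\varrho^{-3\gamma/4}$ for $\varrho>1$. The uniqueness theorem of \cite{ASS} gives $v=\Phi$. This contradicts the choice of $x_j$.
\end{proof}

For $p\ge p_s$ put $\sigma:=\gamma-\alpha\ge0$. Define $\nu(s):=\sigma$ if $p>p_s$, and $\nu(s):=1/s$ if $p=p_s$.

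\begin{lemma}\label{lem:size}
Let $u$ be a singular solution of \eqref{eq:main}. If $p<p_s$, then $u/\Phi$ has a finite positive limit at the origin. If $p_s\le p\le p_s+\varepsilon$, then $V\asymp\nu(\log\Phi)$ near the origin.
\end{lemma}

\begin{proof}
We apply Lemma \ref{lem:mono} with $v=\Phi$ and $W=0$. The extreme values of $V$ on $\Sigma_s$ are
\[
 V_\pm(s)=\exp\Big((p-1)\Big(z_\pm(s)+\frac{\gamma-\alpha}\gamma s\Big)\Big).
\]

Let $p<p_s$. By Lemma \ref{lem:close}, $z_+-z_-\to0$. The choice $g=0$ gives $z_-'\le Ce^{-s/2}$, so $z_\pm$ are bounded above. Since $\alpha>\gamma$, we get $V_+\le Ce^{-cs}$ for some $c\in(0,\frac14]$. The choice $g=Ce^{-cs}$ now gives $z_+'\ge-Ce^{-cs}$. Therefore $z_+$ has a finite limit, and $z_-$ has the same limit.

Let $p_s\le p\le p_s+\varepsilon$. If $\varepsilon$ is small, Lemma \ref{lem:close} and \eqref{eq:lip} give $V_+\le2V_-$ and $|V_\pm'|\le V_\pm/4$ for large $s$. In particular $e^{-s/2}=o(V_\pm)$. We use case (b) with $g=V_-$ for $z_-$, and case (a) with $g=V_+$ for $-z_+$. For large $s$ this gives
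\begin{equation}\label{eq:slopes}
 z_-'\le-\frac{V_-}{2C_0},\qquad z_+'\ge-2C_0V_+ .
\end{equation}
Equivalently, $y_\pm=1/V_\pm$ satisfy
\[
 y_-'\ge(p-1)\Big(\frac1{2C_0}-\frac\sigma\gamma y_-\Big),\qquad y_+'\le(p-1)\Big(2C_0-\frac\sigma\gamma y_+\Big).
\]
Integrating these linear inequalities, we find $y_-\ge c/\nu(s)$ and $y_+\le C/\nu(s)$ for large $s$, with constants depending only on $F$. Since $V_+\le2V_-$, the lemma follows.
\end{proof}

Next we show that all singular solutions have the same leading term.

\begin{lemma}\label{lem:unique}
Let $p_s\le p\le p_s+\varepsilon$. If $u$ and $v$ are singular solutions of \eqref{eq:main}, then $u/v\to1$ at the origin.
\end{lemma}

\begin{proof}
In this proof $c$ and $C$ depend only on $F$. Put $W=\varrho^2v^{p-1}$ and $z=\log(u/v)$, so that $V=We^{(p-1)z}$. By Lemma \ref{lem:close}, \eqref{eq:close} holds near the origin. By Lemma \ref{lem:size}, $V\asymp W\asymp\nu(s)$ on $\Sigma_s=\{v=e^s\}$ for large $s$. Hence
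\[
 m:=\limsup_{x\to0}|z|\le C .
\]

Suppose that $m>0$. After exchanging $u$ and $v$ if necessary, there are $x_j\to0$ with $z(x_j)\to m$. Put
\[
 s_j=\log v(x_j),\qquad\nu_j=\nu(s_j),\qquad m_j=\sup_{s\ge s_j/2}\,\max_{\Sigma_s}|z| .
\]
Then $m_j\to m$. For large $j$ and $s_j/2\le s\le2s_j$, we have $|V-W|\le C\nu_jm$ on $\Sigma_s$.

Consider an annulus of fixed ratio that contains $\Sigma_{s_j}$ well in its interior. There the function $\zeta=e^{m_j}v-u$ is nonnegative and satisfies
\[
 \M^-(D^2\zeta)\le f\le\M^+(D^2\zeta),\qquad f=\varrho^{-2}Wv\,(e^{pz}-e^{m_j}),\qquad|f|\le C\nu_jm\varrho^{-2}v .
\]
Since $\zeta(x_j)/v(x_j)\to0$, the Harnack inequality gives
\begin{equation}\label{eq:u1}
 z_-(s_j)\ge m-C\nu_jm-o(1).
\end{equation}

Apply Lemma \ref{lem:mono}(a) on $[s_j/2,s_j]$ with the constant $g=C\nu_jm$. By \eqref{eq:lip} and $e^{-s_j/8}=o(\nu_j)$, we obtain
\begin{equation}\label{eq:u2}
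 z_-'\le C\nu_jm\qquad\text{on }[3s_j/4,s_j].
\end{equation}
Let $L_j=\delta/\nu_j$, where $\delta=\delta(F)\in(0,\frac14)$ is small. For large $j$, the interval $I_j=[s_j-L_j,s_j]$ lies in $[3s_j/4,s_j]$. Note that $\nu_j\to\sigma\le C\varepsilon$. If $\delta$ and $\varepsilon$ are small, \eqref{eq:u1} and \eqref{eq:u2} give $z_-\ge m/2$ on $I_j$. Hence $W-V\le-c\nu_jm$ on $\Sigma_s$ for $s\in I_j$.

We now apply Lemma \ref{lem:mono}(b) on $I_j$, and use \eqref{eq:u2} at its left endpoint. This gives
\[
 z_-'(s)\le-c\nu_jm+C\nu_jm\,e^{-(s-s_j+L_j)/2}\qquad\text{on }I_j .
\]
Integrating over $I_j$ and using \eqref{eq:u1}, we get
\[
 m_j\ge z_-(s_j-L_j)\ge m+c\delta m-C\nu_jm-o(1).
\]
In the limit, $c\delta\le C\sigma$. This is false if $\varepsilon$ is small in terms of $F$. Hence $m=0$.
\end{proof}

\begin{lemma}\label{lem:exist}
If $1<p\le p_s$, then \eqref{eq:main} has a singular solution.
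\end{lemma}

\begin{proof}
Let $A_r=\{r<|x|<1\}$ and $\delta=\lambda\gamma^2/8$. Let $\mathcal K$ be the closed convex set of nonnegative $v\in C(\overline{A_r})$ with $\varrho^2v^{p-1}\le\delta$. For $v\in\mathcal K$, consider
\[
 F(D^2\psi)+v^{p-1}\psi=0\ \text{ in }A_r,\qquad\psi=1\ \text{ on }\partial B_r,\qquad\psi=r^{2\alpha}\ \text{ on }\partial B_1 .
\]
By \eqref{eq:concave}, the positive multiples of $\varrho^{-\gamma/2}$ are supersolutions. So monotone iteration gives a positive solution $\psi$. It is unique: if $k=\max\psi_1/\psi_2>1$, then $k\psi_2-\psi_1$ violates the strong maximum principle for $\M^-$.

Send $v$ to the multiple $c\psi$ with $\max\varrho^2(c\psi)^{p-1}=\delta$. This is a continuous compact map of $\mathcal K$ into itself. By Schauder's theorem it has a fixed point $u_r$. Then $-F(D^2u_r)=u_r^p$ in $A_r$, and $u_r=O(r^\alpha)$ on $\partial B_1$. Let $x_r$ be a point where $\varrho^2u_r^{p-1}=\delta$.

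Suppose that $x_r\to0$ along a sequence $r\to0$. The functions $|x_r|^\alpha u_r(|x_r|\,\cdot)$ are bounded by $C|x|^{-\alpha}$ and are constant on their inner boundaries. By the H\"older estimates up to the boundary, a subsequence converges to a nontrivial solution in an exterior domain. This contradicts (A).

So $x_r$ stays away from the origin. A subsequence of $u_r$ converges to a positive solution $u$ of \eqref{eq:main}, with $V\le\delta$ and $u=0$ on $\partial B_1$. If $u$ were bounded, $u/\varrho^{-\gamma/2}$ would have an interior maximum. This is impossible, since $\varrho^{-\gamma/2}$ is a barrier in the sense of the proof of Lemma \ref{lem:barrier}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Solutions that are not singular are covered by Lemma \ref{lem:bounded}. The case $p<p_s$ follows from Lemmas \ref{lem:size} and \ref{lem:exist}.

Let $p_s<p\le p_s+\varepsilon$. By (A) and Lemma \ref{lem:upper}, all solutions of \eqref{eq:main} obey a common upper bound if $\varepsilon$ is small. Applied to translations and rescalings, this bound excludes positive solutions in $\R^n$. By (B), there is a positive homogeneous solution $U$. By Lemma \ref{lem:unique}, every singular solution is asymptotic to $U$. In particular, $U$ is the only positive solution that is homogeneous of degree $-\alpha$.
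\end{proof}

\section{Proof of Theorem \ref{thm:serrin}}\label{sec:serrin}

It remains to find the exact constant at the Serrin exponent. We do so by comparison with the homogeneous solutions for slightly larger exponents.

For small $\sigma>0$, let $U_\sigma$ be the homogeneous solution of degree $\sigma-\gamma$ given by Theorem \ref{thm:general}. It solves
\[
 F(D^2U_\sigma)+W_\sigma\varrho^{-2}U_\sigma=0,\qquad W_\sigma:=\varrho^2U_\sigma^{2/(\gamma-\sigma)},
\]
and $W_\sigma$ is homogeneous of degree zero. By Lemmas \ref{lem:close} and \ref{lem:size} and homogeneity, as $\sigma\to0$,
\begin{equation}\label{eq:Us}
 W_\sigma\asymp\sigma,\qquad\sup|x||\nabla\log(U_\sigma/\Phi)|\to0,\qquad\frac{\max W_\sigma}{\min W_\sigma}\to1 .
\end{equation}

\begin{lemma}\label{lem:ell}
If $F$ is convex or concave, then $W_\sigma/\sigma$ converges uniformly to a constant $\ell>0$ as $\sigma\to0$.
\end{lemma}

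\begin{proof}
The functions $\Phi$ and $U_\sigma$ are of class $C^2$. For $0<t<1$ put $G=U_\sigma^t\Phi^{1-t}$ and $\zeta=\nabla\log(U_\sigma/\Phi)$. Then
\[
 \frac{D^2G}G=t\frac{D^2U_\sigma}{U_\sigma}+(1-t)\frac{D^2\Phi}\Phi-t(1-t)\zeta\otimes\zeta .
\]
The quotient $G/U_{t\sigma}$ is homogeneous of degree zero, so it attains its extrema.

Let $F$ be convex. Then $F(D^2G)\le-tW_\sigma\varrho^{-2}G$. At a minimum point of $G/U_{t\sigma}$, \eqref{eq:touch} gives $W_{t\sigma}\ge tW_\sigma$. Thus
\[
 \frac{\max W_{t\sigma}}{t\sigma}\ge\frac{\min W_\sigma}\sigma .
\]
Take the lower limit as $t\to0$, and then the upper limit as $\sigma\to0$. In view of \eqref{eq:Us}, this proves the lemma for convex $F$.

Let $F$ be concave. Then $F(D^2G)\ge-t(W_\sigma\varrho^{-2}+\Lambda|\zeta|^2)G$. Using a maximum point of $G/U_{t\sigma}$, we get
\[
 \frac{\min W_{t\sigma}}{t\sigma}\le\frac{\max(W_\sigma+\Lambda\varrho^2|\zeta|^2)}\sigma .
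\]
It therefore suffices to show that $|\zeta|^2=o(\sigma)$ on $\partial B_1$.

Let $\hat U$ be the multiple of $U_\sigma$ with $\min_{\partial B_1}\hat U/\Phi=1$. The function $\hat U-4^{-\sigma}\Phi$ is nonnegative for $\frac14<|x|<4$, and it is $O(\sigma)$ at some point of $\partial B_1$. It satisfies the Pucci inequalities with a right side of size $O(\sigma)$. By the Harnack inequality, $|\hat U-\Phi|\le C\sigma$ in $A=\{\frac12<|x|<2\}$. By the $C^{2,\delta}$ estimates, $\hat U-\Phi\to0$ in $C^2(\overline A)$. Interpolation now gives
\[
 \|\nabla(\hat U-\Phi)\|^2_{L^\infty(A)}\le C\|\hat U-\Phi\|_{L^\infty(A)}\|\hat U-\Phi\|_{C^2(\overline A)}=o(\sigma).
\]
This implies the required bound on $\zeta$.
\end{proof}

\begin{lemma}\label{lem:constant}
Let $F$ be convex or concave, and let $p=p_s$. Every singular solution of \eqref{eq:main} satisfies $V\log\Phi\to\gamma^2\ell/2$ at the origin.
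\end{lemma}

\begin{proof}
Here $V=(u/\Phi)^{2/\gamma}$. Let $V_-(s)$ be the minimum of $V$ on $\{\Phi=e^s\}$. By Lemmas \ref{lem:close} and \ref{lem:size}, $V=(1+o(1))V_-(s)$ on this set, and $V_-(s)\asymp1/s$.

Fix a small $\delta>0$. By \eqref{eq:slopes}, for large $s$,
\[
 V=(1+O(\delta))V_-(s)\qquad\text{in }D_s:=\{|\log\Phi-s|\le2\delta s\}.
\]
Choose $\sigma=(1-C\delta)V_-(s)/\ell$ with $C=C(F)$ large. By Lemma \ref{lem:ell}, $W_\sigma\le V$ in $D_s$.

We apply Lemma \ref{lem:mono} with $v=U_\sigma$ and $g=0$ to the level sets of $U_\sigma$ that lie in $D_s$. It gives $z_-'\le e^{-c\delta s}$ at those levels which meet $\{s\le\log\Phi\le s+\delta s\}$. By Lemma \ref{lem:close} and \eqref{eq:Us}, the oscillation of $z=\log(u/U_\sigma)$ on each of these level sets is $o(1)$ as $s\to\infty$. So, along any ray, $z$ increases by at most $o(1)$ between $\{\Phi=e^s\}$ and $\{\Phi=e^{s+\delta s}\}$. On the same segment, $\log(U_\sigma/\Phi)$ decreases by exactly $\sigma\delta s/\gamma$. Therefore
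\[
 \frac\gamma2\log\frac{V_-(s)}{V_-(s+\delta s)}\ge\frac{\sigma\delta s}\gamma-o(1).
\]

The choice $\sigma=(1+C\delta)V_-(s)/\ell$, with $-z_+$ in place of $z_-$, gives the opposite inequality. Since $sV_-(s)\asymp1$, we conclude that, for all large $s$,
\[
 \frac1{V_-(s+\delta s)}-\frac1{V_-(s)}=\Big(\frac2{\gamma^2\ell}+O(\delta)\Big)\delta s .
\]
Summing along geometric progressions of ratio $1+\delta$, we see that every limit point of $1/(sV_-(s))$ is within $O(\delta)$ of $2/(\gamma^2\ell)$. As $\delta$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:serrin}]
We have $u/\Phi=V^{\gamma/2}$ and $\log\Phi=\gamma\log(1/|x|)+O(1)$. So the alternative and \eqref{eq:log} follow from Lemmas \ref{lem:bounded} and \ref{lem:size}. Existence is Lemma \ref{lem:exist}, and the statement on quotients is Lemma \ref{lem:unique}.

If $F$ is convex or concave, Lemma \ref{lem:constant} shows that the middle term of \eqref{eq:log} tends to $(\gamma\ell/2)^{\gamma/2}$. For the Pucci operators, $U_\sigma$ is a multiple of $|x|^{\sigma-\gamma}$ and $W_\sigma=\mu\sigma(\gamma-\sigma)$. Hence $\ell=\mu\gamma=\mu(N-2)$, which gives the stated constant.
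\end{proof}

\end{document}
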